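\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fo}{\mathfrak o}\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}\newcommand{\fv}{\mathfrak v}\newcommand{\fw}{\mathfrak w}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
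\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\Sm}{{S^\bullet}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Bernstein--Zelevinsky filtrations and unipotent periods]{Bernstein--Zelevinsky filtrations and unipotent periods for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Bernstein--Zelevinsky filtration from the mirabolic subgroup of $\GL_n$ to every parabolic subgroup of every connected reductive $p$-adic group. The role of derivatives is played by the generalized Whittaker quotients of Jacquet modules. The filtration is governed by an explicit partition of the Lie algebra.

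We use this partition to compute the multiplicity of any irreducible representation of any unipotent subgroup in any smooth representation. In particular, we obtain the dimensions of all degenerate Whittaker spaces and all twisted Jacquet modules of a representation of finite length from the local character expansions of its Jacquet modules. This extends the formula of M\oe glin and Waldspurger to all unipotent periods.

Finally, we prove a theorem of Gelfand--Kazhdan type: two irreducible supercuspidal representations have isomorphic restrictions to a maximal unipotent subgroup if and only if their local character expansions have the same leading terms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General results}
Let $F$ be a finite extension of $\Q_p$, let $G$ be the group of $F$-points of a connected reductive $F$-group, and let $\fg$ be its Lie algebra. We identify $\fg$ with $\fg^*$ by an invariant form. There is no restriction on $p$. All representations are smooth and complex.

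To a nilpotent orbit $\cO\subset\fg$ and a representation $\pi$ one attaches the generalized Whittaker quotient $\pi_\cO$, see \cite{MW,GGS} and \S\ref{subsec:der}. It is a genuine representation of a double cover of the centralizer of an $\mathfrak{sl}_2$-triple for $\cO$.

A \emph{derivative datum} is a pair $d=(P',\cO)$, where $P'=M'N'$ is a parabolic subgroup of $G$ and $\cO$ is a nilpotent orbit of $M'$. Let $\cD$ be the finite set of conjugacy classes of such pairs, and let $\cO_d\subset\fg$ be the $G$-orbit that contains $\cO$. We define the \emph{derivative}
\[
D_d(\pi):=(r_{P'}\pi)_\cO ,
\]
where $r_{P'}$ is the Jacquet functor. We denote by $\widetilde C_d$ the double cover of the reductive centralizer in $M'$ that acts on it. For $M'=\GL_k\times\GL_{n-k}\subset\GL_n$ and $\cO$ the regular orbit of the first factor, this is the $k$-th derivative of \cite{BZ77}, up to normalization and the outer automorphism.

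\begin{introthm}[See \S\ref{sec:A}]\label{thm:A}
Let $P$ be a parabolic subgroup of $G$. There exist $d_1,\dots,d_r\in\cD$, and exact faithful functors $\Psi_i$ from genuine representations of $\widetilde C_{d_i}$ to representations of $P$, such that every representation $\pi$ of $G$ has a functorial $P$-stable filtration
\[
0=\pi_0\subset\pi_1\subset\dots\subset\pi_r=\pi,\qquad \pi_i/\pi_{i-1}\cong\Psi_i(D_{d_i}(\pi)).
\]
\end{introthm}

The functors $\Psi_i$ are explicit. One tensors with an oscillator representation, and then applies a finite sequence of compact inductions and twisted coinvariants. For the stabilizer of a line in $\GL_n$ we recover the filtration of Bernstein and Zelevinsky (Example \ref{ex:GL}). Analogs for other groups have been found in special situations, usually by mapping a subgroup of $P$ onto a mirabolic group, as in \cite[\S2.5]{RS}. We know of no earlier analog for arbitrary $G$ and $P$. In contrast to the mirabolic case, $D_d$ need not preserve finite length and $\Psi_i$ need not preserve irreducibility.

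The filtration has a geometric counterpart, which we now sketch. Let $S\in\fg$ be rational semi-simple, and let $X$ be a sum of vectors of $S$-weights at least $-2$. Let $f$ be the component of $X$ of weight $-2$. Write $S=h+Z$, where $h$ is neutral for $f$ and $Z$ commutes with $h$ and $f$. Increase $t$ from $1$ until a weight of $h+tZ$ that varies with $t$ reaches $0$ or $\pm2$. Replace $S$ by this element and begin again with the same $X$. We show that the process stops. At the end, the parabolic subgroup defined by $Z$ and the orbit of $f$ in its Levi subgroup form a datum $d(S,X)\in\cD$, which is independent of all choices.

Fix a rational semi-simple $x$ that defines $P$. We call $d(\eps x,X)$, for small rational $\eps>0$, the \emph{type} of $X\in\fg$. Types are $P$-invariant, and the $d_i$ in Theorem \ref{thm:A} are exactly the types that occur. Put
\[
Y_d:=\{X\in\cO_d\mid X\text{ has type }d\}.
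\]

These finitely many sets of nilpotent elements control all unipotent periods. Let $U$ be a unipotent algebraic subgroup of $G$, and choose $P$ and $x$ so that $U$ lies in the unipotent radical of $P$. For $\lambda\in\fu^*$ let $\Omega_\lambda$ be its coadjoint orbit, let $\sigma_\lambda$ be the corresponding irreducible representation of $U$, and let
\[
\pi_{U,\lambda}:=(\pi\otimes\sigma_\lambda^\vee)_U,\qquad\text{so that}\quad (\pi_{U,\lambda})^*=\Hom_U(\pi,\sigma_\lambda).
\]
If $\lambda$ is a character then $\pi_{U,\lambda}$ is the usual twisted Jacquet module. The degenerate Whittaker spaces of \cite{MW,GGS} are also special cases, up to duality.

For $Y\subset\fg$ and $k\in\Z$, put $\nu_k(Y):=\infty$ if $Y$ is non-empty and its Zariski closure has dimension greater than $k$. Otherwise let $\nu_k(Y)$ be the number of $k$-dimensional irreducible components of this closure. Dimensions are taken in $\Z_{\geq0}\cup\{\infty\}$, with $0\cdot\infty=0$.

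\begin{introthm}[See \S\ref{sec:B}]\label{thm:B}
Let $Y_d^\lambda:=\{X\in Y_d\mid X|_\fu=\lambda\}$, and let
\[
m_d(\lambda):=\nu_k(Y_d^\lambda),\qquad\text{where } k=\tfrac12(\dim\cO_d-\dim\Omega_\lambda).
\]
Then $m_d(\lambda)\neq0$ if and only if $Y_d^\lambda\neq\emptyset$, and for every representation $\pi$ of $G$
\[
\dim\pi_{U,\lambda}=\sum_{d\in\cD}m_d(\lambda)\dim D_d(\pi).
\]
\end{introthm}

The coefficients $m_d(\lambda)$ have to involve rational points of varieties, see Remark \ref{rem:univ}.

For a representation $\tau$ of finite length, let $c_\cO(\tau)$ be the coefficients of its local character expansion. Let $\WF(\tau)$ be the closure of the union of the orbits with $c_\cO(\tau)\ne0$. By the \emph{leading terms} of $\tau$ we mean the maximal orbits of $\WF(\tau)$, together with their coefficients.

\begin{introcor}[\S\ref{subsec:C}]\label{cor:C}
Let $\pi$ have finite length.
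\begin{enumerate}[(i)]
\item For $d=(P',\cO)$, the number $\dim D_d(\pi)$ is $0$ if $\cO\not\subset\WF(r_{P'}\pi)$. It is $c_\cO(r_{P'}\pi)$ if $\cO$ is maximal in $\WF(r_{P'}\pi)$, and $\infty$ otherwise. Thus the leading terms of the Jacquet modules of $\pi$ determine $\dim\pi_{U,\lambda}$ for all $U$ and $\lambda$.
\item Let $\WF^x(\pi)$ be the union of the $Y_{(P',\cO)}$ with $\cO\subset\WF(r_{P'}\pi)$. Then $\WF^x(\pi)\subset\WF(\pi)$, and
\[
\Hom_U(\pi,\sigma_\lambda)\neq0\iff\lambda\text{ is the restriction to $\fu$ of an element of }\WF^x(\pi).
\]
\item $\dim\pi_{U,t^2\lambda}=\dim\pi_{U,\lambda}$ for all $t\in F^\times$.
\end{enumerate}
\end{introcor}

Let us compare this with earlier results. M\oe glin and Waldspurger \cite{MW}, and Varma \cite{Var} for $p=2$, computed the degenerate Whittaker spaces attached to the maximal orbits of $\WF(\pi)$. They also proved vanishing outside $\WF(\pi)$. Gomez, Gourevitch and Sahi \cite{GGS} constructed epimorphisms between degenerate Whittaker models, and deduced for $\GL_n$ that $\pi_\cO\neq0$ if and only if $\cO\subset\WF(\pi)$. Deng \cite{Deng} recently proved this equivalence for all $G$.

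The results of \cite{MW,GGS,Deng} do not determine the degenerate spaces of non-maximal orbits. Indeed, $\WF(\pi)$ alone does not determine them, as the Jacquet modules of generic representations of $\GL_2$ show. Restriction to arbitrary unipotent subgroups was recently taken up by Liu and Prasad \cite{LP}, who obtain results for generic representations of $\GL_n$.

\subsection{Further results for supercuspidal representations}
Gelfand and Kazhdan \cite{GK} proved that all irreducible supercuspidal representations of $\GL_n$ have the same restriction to the mirabolic subgroup. In particular, they have the same restriction to a maximal unipotent subgroup. For general $G$ we classify the latter restrictions.

\begin{introthm}[\S\ref{subsec:D}]\label{thm:D}
Let $N$ be the unipotent radical of a minimal parabolic subgroup of $G$, and let $\pi,\pi'$ be irreducible supercuspidal representations of $G$. Then $\pi|_N\cong\pi'|_N$ if and only if $\pi$ and $\pi'$ have the same leading terms.

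In particular, if $G$ is quasi-split and adjoint, then all its generic irreducible supercuspidal representations have isomorphic restrictions to $N$.
\end{introthm}

We do not treat archimedean fields or fields of positive characteristic.

\subsection{The structure of our proofs}
The deformation $h+tZ$ comes from \cite{GGS}, and behind it is the root exchange of \cite{GRS}. In \cite{GGS2} it is observed that bigger orbits appear at the critical values of $t$. In \cite{GGKPS} this is iterated, in order to express the automorphic Fourier coefficient of a Whittaker pair through Levi-distinguished coefficients. These are the works closest to ours in method.

We modify the deformation in two ways. First, we take coinvariants only under the weights $\geq2$, and we keep the action of the whole stabilizer of the character in the parabolic subgroup, including all positive weights. Then nothing is lost at a critical value. Leaving it is an equivalence of categories, and arriving at it is the decomposition of an equivariant sheaf along finitely many orbits. This gives Theorem \ref{thm:A}.

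Second, we run the same deformation on elements of $\fg$. This is in the spirit of Simpson's iterated modification of Griffiths transverse filtrations \cite{Sim}. We prove Theorem \ref{thm:B} by showing that both sides of the formula change in the same way when a unipotent group is replaced by a subgroup of codimension one. This is the usual induction of Kirillov theory, cf.\ \cite{CG}.

For Corollary \ref{cor:C} we need $\pi_\cO$ to be infinite-dimensional for the non-maximal orbits in $\WF(\pi)$. We prove this sharpening of Deng's theorem in Appendix \ref{app}, by the lattice method of \cite{Rod,MW,Var}. For Theorem \ref{thm:D} we show that the restriction of a supercuspidal representation to $N$ is determined by its multiplicities. This is a back-and-forth argument like that of \cite{Ell}.

\section{Preliminaries}

\subsection{Notation}
Let $\fo$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $q=|\varpi|^{-1}$. Fix a character $\psi$ of $F$ that is trivial on $\fo$ but not on $\varpi^{-1}\fo$. Fix a non-degenerate invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\fg$. Centralizers are denoted by subscripts.

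We call $S\in[\fg,\fg]$ \emph{rational semi-simple} if $\ad S$ is diagonalizable with eigenvalues in $\Q$. A positive multiple of such an $S$ is the differential of a cocharacter. We write $\fg^S_r$ for the eigenspaces and $\fg^S_{>r},\fg^S_{\geq r}$ for their sums. When these sums involve only positive weights, $U^S_{>r},U^S_{\geq r}$ are the corresponding unipotent groups. The group $P_S:=G_S\ltimes U^S_{>0}$ is parabolic, and all parabolic subgroups arise in this way.

Unipotent subgroups are always algebraic. Each of them lies in the unipotent radical of a minimal parabolic subgroup. For a functional $\lambda$ on a Lie algebra put $\omega_\lambda(Y,Y'):=\lambda([Y,Y'])$. If $\omega_\lambda$ vanishes on the Lie algebra of a unipotent group, then $\psi_\lambda(\exp Y):=\psi(\lambda(Y))$ is a character of this group. Compact induction $\ind$ and Jacquet functors are not normalized.

\subsection{$\mathfrak{sl}_2$-triples}
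We allow the triple $(0,0,0)$. For any $\mathfrak{sl}_2$-triple $(e,h,f)$ we have
\begin{equation}\label{=sl2}
\fg=[f,\fg]\oplus\fg_e=[e,\fg]\oplus\fg_f,\qquad\fg_e\subset\fg^h_{\geq0},\qquad\fg_f\subset\fg^h_{\leq0}.
\end{equation}
A \emph{Whittaker pair} is a pair $(S,f)$ with $S$ rational semi-simple and $f\in\fg^S_{-2}$. A triple $(e,h,f)$ is \emph{adapted} to it if $Z:=S-h$ commutes with the triple. Then $Z$ is rational semi-simple.

\begin{lemma}\label{lem:sl2}
Let $(S,f)$ be a Whittaker pair.
\begin{enumerate}[(i)]
\item Adapted triples exist, and are all conjugate under $G_{S,f}$.
\item $G_{S,f}=C\ltimes\Exp(\fr)$, where $C:=G_{Z,h,f}$ and $\fr:=\fg_f\cap\fg^S_0\cap\fg^Z_{>0}$.
\item If $\varphi\in f+\fg_e$ is nilpotent and $\varphi\neq f$, then $\dim\fg_\varphi<\dim\fg_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Existence is \cite[Lemma 3.0.2]{GGS}. On $\fg^S_0$ the weights of $h$ and $Z$ are opposite, so $\fr=\fg_f\cap\fg_0^S\cap\fg^h_{<0}=\fg_f\cap\fg^S_0\cap[f,\fg]$. If $(e',h',f)$ is also adapted then $h'\in h+\fr=\Ad(\Exp\fr)h$. Since $h$ and $f$ determine $e$, we get (i).

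We have $G_f=G_{h,f}\ltimes\Exp(\fg_f\cap\fg^h_{<0})$, see \cite[\S3.7]{CM}. A cocharacter with differential proportional to $S$ normalizes both factors. Taking fixed points gives (ii).

Over $\overline F$, the slice $f+\fg_e$ meets the orbit of $f$ only at $f$, and the orbit of every nilpotent element of the slice has $f$ in its closure \cite[\S7.4]{Slo}. This gives (iii).
\end{proof}

\begin{lemma}\label{lem:slice}
Let $(e,h,f)$ be a triple and let $T$ be rational semi-simple, with $[T,f]=-cf$ and $[T,e]=ce$. Let $\fa\subset\fg^T_{>0}$ be a subalgebra and $\fb\subset\fg^T_{>-c}$ a subspace, both $\ad T$-stable. Suppose that $[\fa,\fb]\subset\fb$ and $\fb=[\fa,f]\oplus(\fb\cap\fg_e)$. Then every element of $f+\fb$ is $\Exp(\fa)$-conjugate to an element of $f+(\fb\cap\fg_e)$.
\end{lemma}
\begin{proof}
Let $Y\in\fa$ have weight $r$. Conjugation by $\exp Y$ preserves $f+\fb$. It adds $[Y,f]$ to the component of weight $r-c$, and otherwise changes only components of higher weight. Thus we can move the components into $\fg_e$ one by one, in increasing order of weights.
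\end{proof}

\subsection{Equivariant sheaves}
Let $Q$ be a $\sigma$-compact $l$-group. Let $A$ be a closed normal subgroup which is a finite-dimensional $F$-vector space, and on which $Q$ acts linearly. We use the following standard facts, see \cite[\S\S1.13--1.16, 2.23, 5.10--5.12]{BZ76}.

\begin{lemma}\label{lem:sheaf}
Fourier transform identifies representations $M$ of $Q$ with spaces of compactly supported sections of $Q$-equivariant $l$-sheaves on $A^*$. The stalk at $\varphi$ is $M_{A,\psi_\varphi}$. For locally closed $Y\subset A^*$, let $M|_Y$ be the space of compactly supported sections over $Y$.
\begin{enumerate}[(i)]
\item The functor $M\mapsto M|_Y$ is exact. For $Y'$ open in $Y$, the sequence $0\to M|_{Y'}\to M|_Y\to M|_{Y\smallsetminus Y'}\to0$ is exact.
\item For a subspace $B\subset A$ we have $M_{B,\psi_\varphi}=M|_{\varphi+B^\perp}$.
\item Suppose that the orbit $Q\varphi$ is locally closed. Taking the stalk at $\varphi$ is an equivalence from equivariant sheaves on $Q\varphi$ to representations of $Q_\varphi$ on which $A$ acts by $\psi_\varphi$. In particular, $M|_{Q\varphi}\cong\ind_{Q_\varphi}^QM_{A,\psi_\varphi}$.
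\end{enumerate}
\end{lemma}

The space $M$ embeds into the product of all the stalks, and maps onto the sum of any finite number of them. Hence
\begin{equation}\label{=stalks}
\dim M=\sum_{\varphi\in A^*}\dim M_{A,\psi_\varphi}.
\end{equation}

\subsection{Representations of unipotent groups}
Let $U$ be unipotent and $\lambda\in\fu^*$. A \emph{polarization} of $\lambda$ is a subalgebra $\fl\subset\fu$ which is a maximal isotropic subspace for $\omega_\lambda$. Note that $\dim\Omega_\lambda=\rk\omega_\lambda$.

\begin{thm}[\cite{Moo,vD}, see also \cite{Mat}]\label{thm:Kir}
Polarizations exist. The representation $\sigma_\lambda:=\ind_{\Exp\fl}^U\psi_\lambda$ is irreducible and admissible, and its contragredient is $\sigma_{-\lambda}$. Up to isomorphism it depends only on $\Omega_\lambda$. Every irreducible representation of $U$ is of this form.
\end{thm}

It follows that for every polarization $\fl$ of $\lambda$
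\begin{equation}\label{=pol}
\pi_{U,\lambda}\cong\pi_{\Exp\fl,\psi_\lambda}.
\end{equation}

\subsection{Generalized Whittaker quotients}\label{subsec:der}
Let $(S,f)$ be a Whittaker pair. The stabilizer in $P_S$ of the character $\psi_f$ of $U^S_{\geq2}$ is
\[
Q_{S,f}:=G_{S,f}\ltimes U^S_{>0}.
\]
Let $\cC_{S,f}$ be the category of representations of $Q_{S,f}$ on which $U^S_{\geq2}$ acts by $\psi_f$. For a representation $\pi$ of $G$ put
\[
\pi[S,f]:=\pi_{U^S_{\geq2},\psi_f}\in\cC_{S,f}.
\]

Suppose now that $S=h$ is neutral. Then $\omega_f$ is non-degenerate on $\fg^h_1$, and the representation $\sigma_f$ of $U^h_{\geq1}$ is an oscillator representation. Let $\widetilde C$ be the pullback to $C=G_{h,f}$ of the metaplectic cover of $\mathrm{Sp}(\fg^h_1)$; if $\fg_1^h=0$ we take $C\times\{\pm1\}$. It acts on $\sigma_f$. By the Stone--von Neumann theorem \cite[Ch.~2]{MVW}, the functor $W\mapsto\sigma_f\otimes W$ is an equivalence from genuine representations of $\widetilde C$ to $\cC_{h,f}$. For $\cO=Gf$ we define $\pi_\cO$ by
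\begin{equation}\label{=neutral}
\pi[h,f]\cong\sigma_f\otimes\pi_\cO.
\end{equation}
As a vector space, $\pi_\cO=\pi_{U^h_{\geq1},f}$. Its dual is the generalized Whittaker space of \cite{GGS}, up to the sign of $f$.

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We will prove a more general statement, Theorem \ref{thm:A2}, on the representations $\pi[S,f]$.

\subsection{The deformation}\label{subsec:def}
Let $(S,f)$ be a Whittaker pair. Choose an adapted triple and put $S_t:=h+tZ$, so that $S_1=S$.

\begin{defn}
A number $t>0$ is \emph{critical} if $i+tz\in\{0,\pm2\}$ for some joint eigenvalue $(i,z)$ of $(\ad h,\ad Z)$ with $z\neq0$. Let $\kappa$ be the number of critical $t>1$. The \emph{complexity} of $(S,f)$ is the pair $(\dim\fg_f,\kappa)$. We order complexities lexicographically.
\end{defn}

By Lemma \ref{lem:sl2}(i), the complexity depends only on the conjugacy class of $(S,f)$.

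If $\kappa>0$, let $t_1$ be the smallest critical number greater than $1$, and put $S':=S_{t_1}$. If $\kappa=0$ put $t_1:=\infty$. In both cases choose a rational $s\in(1,t_1)$, and put $\Sm:=S_s$ and $Q^\bullet:=Q_{\Sm,f}$.

Superscripts $\pm$ will denote the parts on which the weights of $Z$ are positive or negative. There are no critical numbers in $(1,t_1)$. Therefore, for $r\in\{0,\pm2\}$,
\begin{align}
\fg^\Sm_{>r}&=\fg^S_{>r}\oplus(\fg^S_r)^+,\label{=leave}\\
\fg^\Sm_{>r}&=\fg^{S'}_{>r}\oplus(\fg^{S'}_r)^-\qquad\text{if }\kappa>0.\label{=arrive}
\end{align}
Since $\fg^\Sm_{\geq2}$ is the annihilator of $\fg^\Sm_{>-2}$, it lies between $\fg^S_{>2}$ and $\fg^S_{\geq2}$, and also between $\fg^{S'}_{>2}$ and $\fg^{S'}_{\geq2}$.

If $\kappa=0$ we may take $s$ arbitrarily large. Writing $\fm:=\fg^Z_0$ and $\fn:=\fg^Z_{>0}$, we then have
\begin{equation}\label{=end}
\fg^\Sm_{>0}=\fm^h_{\geq1}\oplus\fn,\qquad\fg^\Sm_{\geq2}=\fm^h_{\geq2}\oplus\fn.
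\end{equation}

We let $P_S$ act on $\fg^S_{-2}$ through its quotient $G_S$.

\begin{lemma}\label{lem:key}
\begin{enumerate}[(i)]
\item $Q_{S,f}\subset Q^\bullet\subset P_S$. The group $Q^\bullet$ acts transitively on $f+(\fg^S_{-2})^+$, and the stabilizer of $f$ is $Q_{S,f}$.
\item Suppose that $\kappa>0$, and let $\varphi\in f+(\fg^{S'}_{-2})^-$. Then $Q^\bullet\subset P_{S'}$, and the complexity of $(S',\varphi)$ is smaller than that of $(S,f)$.
\item For such $\varphi$, no non-zero element of $(\fg^{S'}_0)^-$ commutes with $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $s$ is not critical, Lemma \ref{lem:sl2}(ii) gives $Q^\bullet=C\ltimes U^\Sm_{>0}$. All the inclusions now follow from \eqref{=leave}, \eqref{=arrive} and Lemma \ref{lem:sl2}(ii).

(i) The group $Q^\bullet$ acts on $\fg^S_{-2}$ through $C\ltimes\Exp((\fg^S_0)^+)$, and so preserves $f+(\fg^S_{-2})^+$. The $h$-weights on $(\fg^S_{-2})^+$ are negative, so this space meets $\fg_e$ trivially. Transitivity follows from \eqref{=sl2} and Lemma \ref{lem:slice}, with $T=Z$, $\fa=(\fg^S_0)^+$ and $\fb=(\fg^S_{-2})^+$. The stabilizer is $Q^\bullet\cap Q_{S,f}=Q_{S,f}$.

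(ii) Apply Lemma \ref{lem:slice} with $T=-Z$, $\fa=(\fg^{S'}_0)^-$ and $\fb=(\fg^{S'}_{-2})^-$. After conjugation by an element of $G_{S'}$ we may assume that $\varphi\in f+\fg_e$. The element $\varphi$ is nilpotent. If $\varphi\neq f$ then $\dim\fg_\varphi<\dim\fg_f$ by Lemma \ref{lem:sl2}(iii). If $\varphi=f$ then the complexity is $(\dim\fg_f,\kappa-1)$.

(iii) If such an element commutes with $\varphi$, then its component of largest $Z$-weight commutes with $f$. This contradicts \eqref{=sl2}, since $(\fg^{S'}_0)^-\subset\fg^h_{>0}$.
\end{proof}

\subsection{Types}
Let $S$ be rational semi-simple and $X\in\fg^S_{\geq-2}$. The \emph{symbol} of $(S,X)$ is the component $f$ of $X$ in $\fg^S_{-2}$. We use the notation of \S\ref{subsec:def} for the pair $(S,f)$. By \eqref{=leave}, we have $X\in f+\fg^\Sm_{>-2}$. If $\kappa>0$, then \eqref{=arrive} shows that $X\in\fg^{S'}_{\geq-2}$ and that the symbol of $(S',X)$ lies in $f+(\fg^{S'}_{-2})^-$. By Lemma \ref{lem:key}(ii), the following recursion terminates:
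\begin{equation}\label{=type}
d(S,X):=\begin{cases}\text{the class of }(P_Z,G_Zf)&\text{if }\kappa=0,\\ d(S',X)&\text{if }\kappa>0.\end{cases}
\end{equation}

\begin{prop}\label{prop:type}
The datum $d(S,X)\in\cD$ does not depend on the choices of adapted triples. Moreover, $d(gS,gX)=d(S,X)=d(S,pX)$ for all $g\in G$ and $p\in P_S$.
\end{prop}
\begin{proof}
We use induction on the complexity of $(S,f)$. Fix an adapted triple. The right-hand side of \eqref{=type} does not change when $X$ is replaced by a $Q_{S,f}$-conjugate. This is clear if $\kappa=0$. If $\kappa>0$, it follows from $Q_{S,f}\subset P_{S'}$ and the induction hypothesis.

Any other adapted triple is obtained from ours by some $g\in G_{S,f}$. If $\kappa=0$, it gives a conjugate datum. If $\kappa>0$, it gives $d(gS',X)=d(S',g^{-1}X)=d(S',X)$. This proves the independence of choices, and the first equality follows. The first equality gives the second for $p\in G_S$, and we have already proved the second for $p\in U^S_{>0}\subset Q_{S,f}$.
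\end{proof}

The pairs $(S,f)$ and $(\Sm,f)$ have the same $\kappa$, the same $P_Z$ and the same $S'$. Hence
\begin{equation}\label{=same}
\begin{aligned}
d(\Sm,X)&=d(S,X)&&\text{for }X\in f+\fg^S_{>-2},\\
d(\Sm,X)&=d(S',X)&&\text{for }X\in f+\fg^\Sm_{>-2},\text{ if }\kappa>0.
\end{aligned}
\end{equation}
In particular, $d(\eps x,X)$ is independent of $\eps>0$ once all the eigenvalues of $\ad(\eps x)$ are less than $2$.

\subsection{The filtration}

\begin{thm}\label{thm:A2}
Let $(S,f)$ be a Whittaker pair. Then $\pi[S,f]$ has a finite filtration, functorial in $\pi$, with graded pieces $\Psi_i(D_{d_i}(\pi))$. Here the $\Psi_i$ are exact faithful functors to $\cC_{S,f}$, and the set of the $d_i$ is $\{d(S,X)\mid X\in f+\fg^S_{>-2}\}$.
\end{thm}

Theorem \ref{thm:A} is the case $(S,f)=(\eps x,0)$, since then $Q_{S,f}=P$ and $\pi[S,f]=\pi|_P$.

\begin{proof}
We use induction on the complexity. We first prove the statement for $(\Sm,f)$.

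Suppose that $\kappa=0$, and let $d$ be the class of $(P_Z,G_Zf)$. By \eqref{=end} and \eqref{=neutral},
\[
\pi[\Sm,f]=(r_{P_Z}\pi)[h,f]\cong\sigma_f\otimes D_d(\pi),
\]
where $\sigma_f$ is formed in $G_Z$. This is a filtration with one step.

Suppose that $\kappa>0$. Apply Lemma \ref{lem:sheaf} to the group $P_{S'}/U^{S'}_{>2}$ and its normal subgroup $U^{S'}_{\geq2}/U^{S'}_{>2}\cong\fg^{S'}_2$. The representation $M:=\pi_{U^{S'}_{>2}}$ defines a sheaf on $\fg^{S'}_{-2}$, whose stalk at $\varphi$ is $\pi[S',\varphi]$. Put $E:=f+(\fg^{S'}_{-2})^-$. By \eqref{=arrive} and Lemma \ref{lem:sheaf}(ii), we have $\pi[\Sm,f]=M|_E$ as representations of $Q^\bullet$.

The group $G_{S'}$ has finitely many orbits on $\fg^{S'}_{-2}$. Over $\overline F$ this is a theorem of Vinberg \cite{Vin}, and over $F$ it follows by the finiteness of Galois cohomology \cite{BS}. Order the orbits by decreasing dimension, so that every initial union is open. By Lemma \ref{lem:sheaf}(i),(iii), we obtain a $Q^\bullet$-stable filtration of $M|_E$ with graded pieces $\Phi_\varphi(\pi[S',\varphi])$. Here $\varphi\in E$ runs over representatives of the orbits that meet $E$, and
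\[
\Phi_\varphi:\cC_{S',\varphi}\to\cC_{\Sm,f},\qquad\Phi_\varphi(W):=\bigl(\ind_{Q_{S',\varphi}}^{P_{S'}}W\bigr)\big|_E .
\]
The functor $\Phi_\varphi$ is exact. It is faithful, since the stalk of $\Phi_\varphi(W)$ at $\varphi$ is $W$. By Lemma \ref{lem:key}(ii), the induction hypothesis applies to each $(S',\varphi)$. Applying $\Phi_\varphi$ to the resulting filtrations, we get the required filtration of $\pi[\Sm,f]$. The assertion on the set of data follows from \eqref{=same} and Proposition \ref{prop:type}.

It remains to pass from $\Sm$ to $S$. By \eqref{=leave}, the objects of $\cC_{\Sm,f}$ are the representations of $Q^\bullet/U^S_{>2}$ whose sheaves on $\fg^S_{-2}$ are supported in $f+(\fg^S_{-2})^+$. By Lemmas \ref{lem:key}(i) and \ref{lem:sheaf}(iii), the functor $W\mapsto W_{U^S_{\geq2},\psi_f}$ is an equivalence $\cC_{\Sm,f}\to\cC_{S,f}$. It takes $\pi[\Sm,f]$ to $\pi[S,f]$, and we transport the filtration by it. The set of data is the required one, by \eqref{=same} and the fact that every $Q^\bullet$-orbit in $f+\fg^\Sm_{>-2}$ meets $f+\fg^S_{>-2}$.
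\end{proof}

\begin{example}\label{ex:GL}
Let $G=\GL_n(F)$ and $x=\diag(1,0,\dots,0)$. We work modulo scalars. The group $P$ is the stabilizer of a line $Fv$. Up to conjugacy, the $k$-th step has
\[
S'=\diag(2k,\dots,4,2,0,\dots,0),\qquad f=E_{21}+\dots+E_{k,k-1},\qquad\varphi=f+\sum_{j>k}a_jE_{jk}.
\]
If $a\neq0$, then $\varphi$ is a Jordan block of size $k+1$ and we go on. If $a=0$, we stop with the regular orbit of $\GL_k$ in $\GL_k\times\GL_{n-k}$. Thus the type of $X$ records the dimension of the span of $v,Xv,X^2v,\dots$, and Theorem \ref{thm:A} is the Bernstein--Zelevinsky filtration.
\end{example}

\begin{example}
Let $G=\SO(V)$, and let $P$ be the stabilizer of an isotropic line $Fv$. The computation is the same, except that $a$ is now a vector in a quadratic space. We go on if $a$ is non-zero and isotropic. If $a$ is anisotropic, then $S'$ is neutral for $\varphi$ and we stop.

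Let $k$ be maximal such that $v,Xv,\dots,X^{k-1}v$ form a basis of an isotropic subspace. If this subspace is $X$-stable, the type of $X$ is the regular orbit of the factor $\GL_k$ of a maximal Levi subgroup. Otherwise it is an orbit of $G$ with partition $(2k+1,1,\dots,1)$. So $\pi|_P$ is built from $\GL_k$-derivatives and Bessel quotients of $\pi$.
\end{example}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Fix $\pi$. Let $V\subset G$ be a unipotent subgroup and let $\mathcal Y=(Y_d)_{d\in\cD}$ be any family of $V$-stable subsets of $\fg$. For $\lambda\in\fv^*$ define $Y_d^\lambda$ and $m_d(\lambda)$ by the formulas of Theorem \ref{thm:B}. We say that $(V,\lambda)$ is \emph{balanced for $\mathcal Y$} if both conclusions of that theorem hold. This property depends on $\mathcal Y$ only through the sets $Y_d^\lambda$.

\subsection{Subgroups of codimension one}

\begin{lemma}\label{lem:codim}
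Let $U\subset V$ be a subgroup of codimension one, and let $\lambda\in\fu^*$.
\begin{enumerate}[(i)]
\item If $(V,\lambda')$ is balanced for every extension $\lambda'$ of $\lambda$, then $(U,\lambda)$ is balanced.
\item Let $\lambda'$ be an extension of $\lambda$ such that the radical of $\omega_{\lambda'}$ lies in $\fu$. Then $(V,\lambda')$ is balanced if and only if $(U,\lambda)$ is balanced.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $[\fv,\fv]\subset\fu$. Let $\eta\in\fv^*$ have kernel $\fu$. Then $\eta$ is fixed by $V$, and the extensions $\lambda_c:=\lambda'+c\eta$, $c\in F$, all define the same form $\omega$ on $\fv$.

Suppose first that the radical of $\omega$ lies in $\fu$. Then $\rk\omega_\lambda=\rk\omega-2$, and a polarization of $\lambda$ is also a polarization of $\lambda'$. By \eqref{=pol}, $\pi_{U,\lambda}\cong\pi_{V,\lambda'}$.

Since $\eta$ vanishes on the radical, there exists $a\in\fv$ with $\ad^*(a)\lambda'=\eta$. Then $\Ad^*(\exp ca)\lambda'=\lambda_c$. Thus $(c,X)\mapsto\Ad(\exp ca)X$ is an isomorphism of varieties
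\[
F\times\{X\mid X|_\fv=\lambda'\}\to\{X\mid X|_\fu=\lambda\},
\]
and it maps $F\times Y_d^{\lambda'}$ onto $Y_d^\lambda$. So $\nu_{k+1}(Y^\lambda_d)=\nu_k(Y_d^{\lambda'})$ for all $k$, and $m_d(\lambda)=m_d(\lambda')$. This proves (ii), and also (i) in this case.

Suppose now that the radical of $\omega$ does not lie in $\fu$. Then $\rk\omega_\lambda=\rk\omega$. Let $\fl'$ be a polarization of $\lambda'$. It is a polarization of every $\lambda_c$. It contains the radical, so $\fl:=\fl'\cap\fu$ has codimension one in $\fl'$ and is a polarization of $\lambda$. Applying \eqref{=stalks} to the representation $\pi_{\Exp\fl,\psi_\lambda}\otimes\psi_{\lambda'}^{-1}$ of $\Exp\fl'/\Exp\fl\cong F$, we get
\[
\dim\pi_{U,\lambda}=\sum_{c\in F}\dim\pi_{V,\lambda_c}.
\]
It is therefore enough to show that $m_d(\lambda)=\sum_cm_d(\lambda_c)$.

The set $Y^\lambda_d$ is the union of the sets $Y_d^{\lambda_c}$, which lie in disjoint affine subspaces. The same $k$ is used for all of them. If only finitely many are non-empty, the equality is clear. Otherwise the sum is $\infty$, because every $(V,\lambda_c)$ is balanced. In this case the closure of $Y_d^\lambda$ contains infinitely many disjoint non-empty closed subsets of dimension at least $k$. So its dimension is greater than $k$, and $m_d(\lambda)=\infty$.
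\end{proof}

Any subalgebra of a nilpotent Lie algebra is joined to it by a chain of subalgebras with steps of codimension one. Hence part (i) holds for all subgroups $U\subset V$.

\subsection{The induction}
For rational semi-simple $S$, let $\mathcal Y(S)$ be the family of sets
\[
Y_d(S):=\{X\in\cO_d\cap\fg^S_{\geq-2}\mid d(S,X)=d\}.
\]
They are $P_S$-stable by Proposition \ref{prop:type}.

\begin{prop}\label{prop:B2}
Let $(S,f)$ be a Whittaker pair, and let $\lambda\in(\fg^S_{>0})^*$ agree with $f$ on $\fg^S_{\geq2}$. Then $(U^S_{>0},\lambda)$ is balanced for $\mathcal Y(S)$.
\end{prop}

For $(S,f)=(\eps x,0)$ there is no condition on $\lambda$, and $Y_d(S)=Y_d$. Thus Theorem \ref{thm:B} follows from this proposition and Lemma \ref{lem:codim}(i).

\begin{proof}
We again use induction on the complexity, and treat $(\Sm,f)$ first. Put $\fv:=\fg^\Sm_{>0}$ and $V:=\Exp\fv$. Let $\mu\in\fv^*$ agree with $f$ on $\fg^\Sm_{\geq2}$. Note that every $X$ with $X|_\fv=\mu$ lies in $f+\fg^\Sm_{>-2}$.

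Suppose that $\kappa=0$, and let $d$ be the class of $(P_Z,G_Zf)$. By \eqref{=end}, $\fv=\fm^h_1\oplus\fg^\Sm_{\geq2}$. The form $\omega_\mu$ is non-degenerate on the first summand, and the second summand is its radical. After conjugation by $V$ we may assume that $\mu=f|_\fv$. By \eqref{=pol}, $\pi_{V,\mu}\cong D_d(\pi)$. Only the set $Y_d(\Sm)^\mu$ can be non-empty, so we have to show that $m_d(\mu)=1$.

Let $X\in Y_d(\Sm)^\mu$. By Lemma \ref{lem:slice}, with $T=\Sm$, $\fa=\fv$ and $\fb=\fg^\Sm_{>-2}$, we can write $X=\Ad(v)\varphi$ with $v\in V$ and $\varphi\in f+\fg_e$. Since $X\in Gf$, Lemma \ref{lem:sl2}(iii) gives $\varphi=f$. Then $v$ fixes $\mu$, so $v\in U^\Sm_{\geq2}$. Conversely, $\Ad(v)f\in Y_d(\Sm)^\mu$ for every such $v$. Thus the closure of $Y_d(\Sm)^\mu$ is irreducible of dimension $\dim[f,\fg^\Sm_{\geq2}]$. The form $\omega_f$ pairs the weight $r$ with the weight $2-r$, so
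\[
\dim\cO_d=\rk\omega_f=2\dim[f,\fg^\Sm_{\geq2}]+\dim\fm^h_1.
\]
Since $\dim\Omega_\mu=\dim\fm^h_1$, we get $m_d(\mu)=1$.

Suppose that $\kappa>0$. By \eqref{=arrive}, $\fv=(\fg^{S'}_0)^-\oplus\fv'$, where $\fv':=\fg^{S'}_{>0}$. On $\fg^{S'}_{\geq2}$, the functional $\mu$ agrees with some $\varphi\in f+(\fg^{S'}_{-2})^-$. By Lemma \ref{lem:key}(ii) and the induction hypothesis, $(\Exp\fv',\mu|_{\fv'})$ is balanced for $\mathcal Y(S')$. This family is $V$-stable, since $V\subset P_{S'}$.

If $Y\in\fv$ has component $Y_0$ in $(\fg_0^{S'})^-$, then
\[
\omega_\mu(Y,Y')=\langle[\varphi,Y_0],Y'\rangle\qquad\text{for all }Y'\in\fg^{S'}_2.
\]
By Lemma \ref{lem:key}(iii), for every subalgebra $\fw$ between $\fv'$ and $\fv$, the radical of $\omega_\mu|_\fw$ lies in $\fv'$. Applying Lemma \ref{lem:codim}(ii) along a chain from $\fv'$ to $\fv$, we see that $(V,\mu)$ is balanced for $\mathcal Y(S')$. By \eqref{=same}, it is balanced for $\mathcal Y(\Sm)$.

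Finally, let $\lambda$ be as in the statement. We have $\fg^\Sm_{\geq2}\subset\fg^S_{\geq2}\subset\fg^S_{>0}\subset\fv$. So every extension of $\lambda$ to $\fv$ is one of the functionals $\mu$ above. By Lemma \ref{lem:codim}(i), $(U^S_{>0},\lambda)$ is balanced for $\mathcal Y(\Sm)$. By \eqref{=same}, it is balanced for $\mathcal Y(S)$.
\end{proof}

\begin{remark}\label{rem:univ}
Let $G=\GL_{2n}(F)$ and $\pi=C^\infty(\mathbb P^{2n-1}(F))$. Identify the unipotent radical of type $(n,n)$, and its dual, with the space of $n\times n$ matrices. The twisted Jacquet module of $\pi$ is a line at a matrix of rank one, and is zero at matrices of higher rank. Let $U$ be a subspace of the radical and $\lambda\neq0$. By \eqref{=stalks}, $\dim\pi_{U,\lambda}$ is the number of rank one matrices that extend $\lambda$.

Linear conditions on symmetric rank one matrices with corner entry $1$ are arbitrary quadratic equations in $n-1$ variables. Hence the number of $F$-points of any affine variety is equal to some $\dim\pi_{U,\lambda}$.
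\end{remark}

\section{Wave-front sets and supercuspidal representations}

\subsection{Proof of Corollary \ref{cor:C}}\label{subsec:C}
For a test function $\phi$ on $\fg$ put $\widehat\phi(X):=\int\phi(Y)\psi(\langle X,Y\rangle)\,dY$. Let $\tau$ have finite length. By \cite{HC}, for $\phi$ supported near $0$ we have
\begin{equation}\label{=LCE}
\tr\tau(\phi\circ\log)=\sum_\cO c_\cO(\tau)\,\mu_\cO(\widehat\phi\,).
\end{equation}
Here $\mu_\cO$ is the positive invariant measure on $\cO$, normalized as in \cite{MW}. It is a Radon measure on $\fg$, and $\mu_\cO(t^2E)=|t|^{\dim\cO}\mu_\cO(E)$.

\begin{thm}[{\cite{MW,Var}, see \cite[Theorem 4.3.1]{GGS}}]\label{thm:MW}
Let $(S,f)$ be a Whittaker pair such that $S$ is the differential of a cocharacter, and let $W:=\tau_{U^S_{\geq1},f}$. If $W\neq0$ then $f\in\WF(\tau)$. If $Gf$ is maximal in $\WF(\tau)$ then $\dim W=c_{Gf}(\tau)>0$.
\end{thm}

\begin{prop}[See Appendix \ref{app}]\label{prop:inf}
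If $\cO$ is a non-maximal orbit in $\WF(\tau)$, then $\dim\tau_\cO=\infty$.
\end{prop}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Jacquet functors preserve finite length. So (i) follows from Theorem \ref{thm:MW}, Proposition \ref{prop:inf} and Theorem \ref{thm:B}. The equivalence in (ii) follows from (i) and Theorem \ref{thm:B}.

If $d=(P_Z,G_Zf)$, then $D_d(\pi)=\pi_{U^S_{\geq1},f}$ for $S=h+tZ$ and $t$ large. We can choose $t$ so that $S$ is the differential of a cocharacter. By Theorem \ref{thm:MW}, $D_d(\pi)\neq0$ implies $\cO_d\subset\WF(\pi)$. This gives the inclusion in (ii).

Multiplying $X$ by $t^2$ multiplies all the symbols in \eqref{=type} by $t^2$, and does not change the elements $h$ and $Z$. Since $t^2f\in G_Zf$, the type is unchanged. Thus $t^2Y_d=Y_d$, which gives (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}\label{subsec:D}
The group $N$ is an increasing union of compact open subgroups. Call a representation of $N$ \emph{elementary} if it has the form $\ind_K^N\rho$, with $K$ compact open and $\rho$ finite-dimensional. By induction in stages we may enlarge $K$. In particular, finite sums of elementary representations are elementary.

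For irreducible $\sigma$ put $m(M,\sigma):=\dim(M\otimes\sigma^\vee)_N$. This is additive on direct sums. By Theorem \ref{thm:Kir},
\[
m(\ind_K^N\rho,\sigma)=\dim\Hom_K(\rho,\sigma)<\infty.
\]

\begin{lemma}\label{lem:elem}
If $\pi$ is irreducible and supercuspidal, then $\pi|_N$ is a countable direct sum of elementary representations.
\end{lemma}
\begin{proof}
After a twist by an unramified character we may assume that $\pi$ is unitary. Its matrix coefficients are compactly supported on $N$. Let $E\subset\pi$ be finite-dimensional. Let $K\subset N$ be a compact open subgroup, so large that $\pi(n)E\perp E$ for $n\in N\smallsetminus K$. Let $\rho$ be the span of $\pi(K)E$. Then the spaces $\pi(n)\rho$, $n\in N/K$, are pairwise orthogonal. So $E$ generates $\ind_K^N\rho$.

If we enlarge $E$ and $K$, the old submodule is induced from a subrepresentation of the new $\rho$. It therefore has an elementary complement in the new submodule. Since $\pi$ has countable dimension, the lemma follows.
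\end{proof}

\begin{lemma}\label{lem:rank}
Let $M$ and $M'$ be countable direct sums of elementary representations. If $m(M,\sigma)=m(M',\sigma)$ for all irreducible $\sigma$, then $M\cong M'$.
\end{lemma}
\begin{proof}
Write $M=\bigoplus I_j$ and $M'=\bigoplus I'_j$, allowing zero summands. We claim that if $I$ is elementary and $m(I,\sigma)\leq m(M',\sigma)$ for all $\sigma$, then some $I'_1\oplus\dots\oplus I'_j$ is the direct sum of a copy of $I$ and an elementary representation.

Choose compact open subgroups $K_1\subset K_2\subset\cdots$ that exhaust $N$, and finite-dimensional representations $\rho_j,\rho'_j$ of $K_j$, such that
\[
I=\ind_{K_j}^N\rho_j,\qquad I_1'\oplus\dots\oplus I_j'=\ind_{K_j}^N\rho_j',
\]
and such that $\rho_{j+1}=\ind_{K_j}^{K_{j+1}}\rho_j$ and $\rho'_{j+1}\supset\ind_{K_j}^{K_{j+1}}\rho'_j$. Let $T_j$ be the finite set of irreducible representations of $K_j$ that occur more often in $\rho_j$ than in $\rho'_j$. If some $T_j$ is empty, the claim holds.

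Suppose that all the $T_j$ are non-empty. By Frobenius reciprocity, the restriction to $K_j$ of any element of $T_{j+1}$ contains an element of $T_j$. By K\"onig's lemma there is a chain $\tau_1\subset\tau_2\subset\cdots$ with $\tau_j\in T_j$. Its union $\sigma$ is an irreducible smooth representation of $N$. For $j\geq k$ we have
\[
\infty>m(I,\sigma)\geq\dim\Hom_{K_j}(\rho_j,\tau_j)>\dim\Hom_{K_j}(\rho'_j,\tau_j)\geq\dim\Hom_{K_k}(\rho'_k,\tau_j).
\]
Letting $j\to\infty$ and then $k\to\infty$, we get $m(I,\sigma)>m(M',\sigma)$. This contradiction proves the claim.

We now construct the isomorphism in steps. Suppose that we have decompositions
\[
I_1\oplus\dots\oplus I_j=A\oplus B,\qquad I'_1\oplus\dots\oplus I'_k=A'\oplus B'
\]
into elementary representations, and an isomorphism $A\cong A'$. The multiplicities of $A$ are finite. So $B\oplus I_{j+1}\oplus\cdots$ and $B'\oplus I'_{k+1}\oplus\cdots$ have equal multiplicities. By the claim, $B\oplus I_{j+1}$ splits off a finite partial sum of the latter. This gives decompositions of the same kind, in which the new $A$ is $I_1\oplus\dots\oplus I_{j+1}$ and the new isomorphism extends the old one. Alternating the roles of $M$ and $M'$, we exhaust both.
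\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By Theorem \ref{thm:MW} and Proposition \ref{prop:inf}, $\pi$ and $\pi'$ have the same leading terms if and only if $\dim\pi_\cO=\dim\pi'_\cO$ for all $\cO$. These equalities hold if $\pi|_N\cong\pi'|_N$, because every group $U^h_{\geq1}$ is conjugate to a subgroup of $N$.

Conversely, suppose that they hold. All proper Jacquet modules of $\pi$ and $\pi'$ vanish, so $\dim D_d(\pi)=\dim D_d(\pi')$ for all $d$. By Theorems \ref{thm:B} and \ref{thm:Kir}, $m(\pi,\sigma)=m(\pi',\sigma)$ for all irreducible representations $\sigma$ of $N$. Lemmas \ref{lem:elem} and \ref{lem:rank} give $\pi|_N\cong\pi'|_N$.

If $G$ is quasi-split and adjoint, the regular nilpotent elements form a single orbit $\cO$, which is dense in the nilpotent cone. For generic irreducible $\pi$ it is the only maximal orbit of $\WF(\pi)$, and $c_\cO(\pi)=1$ by the uniqueness of Whittaker models \cite{Sha}.
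\end{proof}

\appendix
\section{Lattices and the proof of Proposition \ref{prop:inf}}\label{app}

Let $(e,h,f)$ be a triple with $f\in\cO$. We grade $\fg$ by $h$ and write $\omega:=\omega_f$. We will construct spaces $V_n\subset\tau$ such that $\dim V_n\leq\dim\tau_\cO$ and $\dim V_n\to\infty$.

The form $\omega$ is non-degenerate on $[e,\fg]$, and its radical is $\fg_f$. Choose complementary Lagrangians $\fl_1^\pm\subset\fg_1$, and put
\[
\fl^+:=\fl_1^+\oplus\fg_{\geq2},\qquad\fl^-:=\fl_1^-\oplus([e,\fg]\cap\fg_{\leq0}).
\]
These are complementary Lagrangians in $[e,\fg]$. Let $Y^\pm$ denote the components of $Y$ in $\fl^\pm$, with respect to $\fg=\fl^+\oplus\fl^-\oplus\fg_f$. Choose graded lattices $\Lambda^\pm\subset\fl^\pm$ that are dual under $\omega$, and a graded lattice $\Lambda^0\subset\fg_f$. Put $\Lambda:=\Lambda^+\oplus\Lambda^-$ and $\Gamma:=\Lambda\oplus\Lambda^0$.

Choose $b$ such that $\varpi^{-b}\Gamma$ contains $\frac12\Gamma$ and all the $\varpi^{1-j}\Lambda_j^+$. Below, $c$ is a large fixed integer, and $n$ is large compared to $c$. Put
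\[
\fk_n:=\varpi^n\Lambda\oplus\varpi^{2n-c}\Lambda^0,\qquad K_n:=\exp\fk_n.
\]
For $Y,Y'\in\varpi^{n-b}\Gamma$, the Campbell--Hausdorff formula gives
\[
\log(\exp Y\exp Y')\in Y+Y'+\tfrac12[Y,Y']+\varpi^{3n-c'}\Gamma\subset Y+Y'+\varpi^{2n-c}\Gamma,
\]
with $c'$ independent of $n$. Thus $K_n$ is a normal subgroup of $\exp(\varpi^{n-b}\Gamma)$, and the quotient is $\varpi^{n-b}\Gamma/\fk_n$.

Let $\beta(Y):=\langle f,Y\rangle-\frac12\omega(Y^-,Y^+)$. For $Y,Y'\in\varpi^{n-b}\Gamma$ we have, modulo $\varpi^{2n}\fo$,
\[
\beta(\log(\exp Y\exp Y'))\equiv\beta(Y)+\beta(Y')+\omega(Y^+,Y'^-).
\]
Hence $\chi_n(\exp Y):=\psi(\varpi^{-2n}\beta(Y))$ is a character of $K_n$. In the same way, for $Y\in\varpi^{n-b}\Gamma$ and $Y'\in\fk_n$,
\begin{equation}\label{=twist}
\chi_n(\exp Y\exp Y'\exp(-Y))=\chi_n(\exp Y')\,\psi(\varpi^{-2n}\omega(Y,Y')).
\end{equation}
Let $V_n\subset\tau$ be the $\chi_n$-eigenspace of $K_n$, and let $p_n$ be the projection onto it given by averaging over $K_n$.

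\begin{lemma}
$\dim V_n\leq\dim\tau_\cO$ for all large $n$.
\end{lemma}
\begin{proof}
Let $a$ be the value at $\varpi^{-1}$ of the cocharacter with differential $h$. It acts on $\fg_j$ by $\varpi^{-j}$. Put $\fk^*:=\Ad(a)\fk_{n+1}$. Since $\beta$ is homogeneous of weight $2$, the space $\tau(a)V_{n+1}$ is the eigenspace of $K^*:=\exp\fk^*$ for the character $\exp Y\mapsto\psi(\varpi^{-2n}\beta(Y))$.

The $\fl^+$-part of $\fk^*$ contains that of $\fk_n$, and its other two parts are contained in those of $\fk_n$. So $K^*=L^*(K^*\cap K_n)$, where $L^*:=\exp(\fk^*\cap\fl^+)$. Therefore the averaging operator $R$ over $L^*$, against this character, maps $V_n$ to $\tau(a)V_{n+1}$. By \eqref{=twist} and the duality of $\Lambda^\pm$, we have $p_n\tau(l)p_n=0$ for $l\in L^*\smallsetminus K_n$. Thus $p_nRp_n=[L^*:L^*\cap K_n]^{-1}p_n$, and $R$ is injective on $V_n$.

Now put $V_n':=\tau(a^n)V_n$ and $L_n:=\exp\bigl(\bigoplus_j\varpi^{n(1-j)}\Lambda_j^+\bigr)$. We have shown that averaging over $L_{n+1}$ against $\psi_f$ embeds $V'_n$ into $V'_{n+1}$. Hence averaging over $L_m$ is injective on $V_n'$ for all $m>n$. The groups $L_m$ increase, and their union contains $U^h_{\geq2}$. It follows that $V'_n$ embeds into $\tau[h,f]\cong\sigma_f\otimes\tau_\cO$.

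The image is fixed by $\exp\Lambda_1^+$ and $\exp\Lambda_1^-$. In $\sigma_f=C_c^\infty(\fl_1^-)$, such vectors form the line spanned by the characteristic function of $\Lambda^-_1$. The lemma follows.
\end{proof}

\begin{lemma}
If $\cO$ is a non-maximal orbit in $\WF(\tau)$, then $\dim V_n\to\infty$.
\end{lemma}
\begin{proof}
Let $\tilde\fk_n:=2\varpi^n\Lambda\oplus\varpi^{2n-c}\Lambda^0$. On $\exp\tilde\fk_n$, the character $\chi_n$ is $\exp Y\mapsto\psi(\varpi^{-2n}\langle f,Y\rangle)$. Let $\widetilde V_n$ be its eigenspace. By \eqref{=twist}, all the extensions of this character to $K_n$ are conjugate to $\chi_n$ by elements of $\exp(\frac12\varpi^n\Lambda)$. Hence $\dim\widetilde V_n=[\Lambda:2\Lambda]\dim V_n$.

Let $A:=\frac12[f,\Lambda]$, and let $B\subset\fg_e$ be $\varpi^c$ times the lattice dual to $\Lambda^0$. The lattice dual to $\tilde\fk_n$ is $\varpi^{-2n}(\varpi^nA+B)$. Put $E_n:=f+\varpi^nA+B$. By \eqref{=LCE},
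\[
\dim\widetilde V_n=\sum_{\cO'}c_{\cO'}(\tau)\,\mu_{\cO'}(\varpi^{-2n}E_n)=\sum_{\cO'}c_{\cO'}(\tau)\,q^{n\dim\cO'}\mu_{\cO'}(E_n).
\]

Let $Y\in\frac12\varpi^n\Lambda$. Since $c$ and $n$ are large, $\Ad(\exp Y)$ preserves the lattice $\varpi^{n+1}A+B$, and takes $f$ to $f+[Y,f]$ modulo this lattice. So $E_n$ is a disjoint union of $q^{\dim\cO}$ conjugates of $E_{n+1}$. Therefore $\mu_{\cO'}(E_n)=b_{\cO'}q^{-n\dim\cO}$, with $b_{\cO'}$ independent of $n$. The set $E_n$ is a small neighborhood of $f$. So $b_{\cO'}>0$ if $\cO\subset\overline{\cO'}$, and $b_{\cO'}=0$ otherwise. We obtain
\[
\dim\widetilde V_n=\sum_{\overline{\cO'}\supset\cO}c_{\cO'}(\tau)\,b_{\cO'}\,q^{n(\dim\cO'-\dim\cO)}.
\]
Among the orbits that contribute to this sum, those of largest dimension are maximal in $\WF(\tau)$. Their coefficients are positive by Theorem \ref{thm:MW}. Their dimension is greater than $\dim\cO$, because $\cO$ is not maximal. The lemma follows.
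\end{proof}

The two lemmas prove Proposition \ref{prop:inf}.

\end{document}
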